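\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Da}{\Lambda^\alpha}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\om}{\omega}
\newcommand{\ob}{\bar\omega}
\newcommand{\hP}{\widehat\Phi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\allowdisplaybreaks

\begin{document}
\title{\bf On vanishing fractional viscosity and large time asymptotics for systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
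\maketitle

\begin{abstract}
We study the strictly hyperbolic, genuinely nonlinear $n\times n$ system
$u_t+\varepsilon(-\partial_x^2)^{\alpha/2}u+f(u)_x=0$ with $\alpha\in(1,2)$.
For initial data of small total variation, we prove that the total variation stays bounded uniformly in $t$ and $\varepsilon$, and that solutions converge to the unique entropy solution as $\varepsilon\to0$. This is a counterpart, for anomalous diffusion, of the theorem of Bianchini and Bressan. For fixed $\varepsilon$ and $t\to\infty$, the solution approaches the solution of the Riemann problem determined by its limits at $\pm\infty$, uniformly away from the shocks.

\medskip
\noindent{\bf AMS Subject Classification:} 35L65, 35R11, 35B25, 35B40.

\medskip
\noindent{\bf Key words:} fractal conservation laws, hyperbolic systems, vanishing viscosity, total variation, Riemann problem.
\end{abstract}

\section{Introduction}

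This paper is concerned with the Cauchy problem for the system of nonlocal conservation laws
\begin{align}
&u_t+\varepsilon\Da u+f(u)_x=0,\qquad x\in\R,\ t>0,\label{eq}\\
&u(x,0)=u_0(x),\label{ini}
\end{align}
where $u$ takes values in an open set $\mathcal U\subset\R^n$ and $\Da$ is the Fourier multiplier with symbol $|\xi|^\alpha$, $1<\alpha<2$. The flux $f$ is smooth. We assume that $A=Df$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, with dual bases $r_k$, $l_k$ of right and left eigenvectors, and that every field is genuinely nonlinear:
\begin{equation}\label{gnl}
\beta_k=D\lambda_k\cdot r_k>0,\qquad k=1,\dots,n.
\end{equation}
Isentropic gas dynamics and the shallow water equations are examples. For $n=1$ and $f(u)=u^2/2$, \eqref{eq} is the fractal Burgers equation of \cite{BFW}.

Our starting point is the theorem of Karch, Miao and Xu \cite{KMX}, who showed that solutions of the fractal Burgers equation with step-like data, $u_-<u_+$, approach the rarefaction wave. This carried a classical result of Il'in and Oleinik \cite{IO} over to anomalous diffusion. The change of variables
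\begin{equation}\label{scale}
(x,t)\mapsto \varepsilon^{-1/(\alpha-1)}(x,t)
\end{equation}
removes $\varepsilon$ from \eqref{eq}. Hence such a theorem is an instance of a more general question: does fractional viscosity select the entropy solution of
\begin{equation}\label{hyp}
u_t+f(u)_x=0\,?
\end{equation}

For one equation the answer is positive \cite{Dr,DGV}, and much more is known. The optimal exponents of convergence toward rarefaction waves were found recently by Phan and Stefanov \cite{PS}. Shock profiles were constructed in \cite{Ch}, and their stability and inviscid limit were studied in \cite{AU,AKV}. For $\alpha\le1$ the asymptotic profiles are different \cite{AIK,AB}. The scalar theory rests on the maximum principle and on $L^1$-contraction, and both fail for systems.

For systems, global solutions of \eqref{hyp} with small total variation were constructed by Glimm \cite{Gl}. Bianchini and Bressan \cite{BB} proved that they are the limits of solutions of \eqref{eq} with $\alpha=2$. Their method was extended by Bianchini to the semidiscrete upwind scheme and to the Jin--Xin relaxation \cite{Bi1,Bi2}. It decomposes $u_x$ along a finite dimensional center manifold of travelling waves. No such manifold is available for $\Da$. Moreover, waves at distance $h$ now interact at the algebraic rate $h^{-\alpha}$. To our knowledge, no uniform bound on the total variation has been obtained for general systems with $\alpha<2$.

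We prove such a bound and answer the question above. Below, $S_t$ is the semigroup of entropy solutions of \eqref{hyp} from \cite{BB}.

\begin{theorem}\label{th1}
Let $\alpha\in(1,2)$, assume \eqref{gnl}, and let $\mathcal K\subset\mathcal U$ be compact. There exist $\delta_0,C>0$ with the following property. If
\begin{equation}\label{small}
u_0(-\infty)\in\mathcal K\quad\text{and}\quad \TV u_0\le\delta_0,
\end{equation}
then for every $\varepsilon>0$ problem \eqref{eq}--\eqref{ini} has a unique global solution $u^\varepsilon$, smooth for $t>0$, and for all $t,s\ge0$
\begin{align}
\TV u^\varepsilon(t)&\le C\,\TV u_0,\label{bv}\\
\|u^\varepsilon(t)-u^\varepsilon(s)\|_1&\le C\,\TV u_0\,\big(|t-s|+(\varepsilon|t-s|)^{1/\alpha}\big).\label{time}
\end{align}
As $\varepsilon\to0$, we have $u^\varepsilon(t)\to S_tu_0$ in $L^1_{loc}(\R)$, locally uniformly in $t\ge0$. The same limit is obtained for data $u_0^\varepsilon$ which satisfy \eqref{small} and tend to $u_0$ in $L^1_{loc}(\R)$.
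\end{theorem}

Our second result extends the convergence in \cite{KMX}, for small data and without a rate, to systems and to all wave patterns.

\begin{theorem}\label{th2}
Under the assumptions of Theorem \ref{th1}, let $u$ be the solution for a fixed $\varepsilon>0$. Let $U(x/t)$ be the entropy solution of the Riemann problem for \eqref{hyp} with the states $u_0(\pm\infty)$. If $F\subset\R$ is closed and contains none of the (at most $n$) shock speeds of $U$, then
\[
\lim_{t\to\infty}\ \sup_{x/t\in F}|u(x,t)-U(x/t)|=0 .
\]
In particular, $\|u(t)-U(\cdot/t)\|_\infty\to0$ if $U$ consists of rarefaction waves.
\end{theorem}

\begin{remark}
From \cite{BB} we take the plan of splitting $u_x$ into $n$ scalar waves with integrable sources, and the use of transversal, length and area functionals. Three other ingredients deal with the nonlocal operator. The center manifold is replaced by an exact diagonalization of the linearized flux operator (Lemma \ref{diag}), in the spirit of the decoupling in \cite{Ta}. The area functional is given a weight which turns compression into long range dissipation (Lemma \ref{area}). This just fails to control the leading interaction term. That term is then shown to damp a transported quantity (Lemma \ref{swept}), by the mechanism behind the energy estimate of Goodman \cite{Go}.
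\end{remark}

Section 2 contains the operator calculus. The bound \eqref{bv} is proved in Section 3, and the proofs of both theorems are completed in Section 4. Section 5 discusses the hypotheses.

\medskip
{\bf Notation.} We write $\|\cdot\|_p$ for the norm in $L^p(\R)$, $\br h=(1+h^2)^{1/2}$, $z^\pm=\max\{0,\pm z\}$, and $[x,y]$ for the interval with endpoints $x,y$ in either order. An operator and its kernel are denoted by the same letter, and a subscript $y$ on an operator means that it acts in the variable $y$. We put
\[
z^\sharp(x)=\sum_{s\le30}\ \sup_{|x'-x|\le1}|\partial^sz(x')|,
\]
and similarly for functions of two space variables. Constants $C$, and those implied by $\ls$, depend only on $\alpha,f,\mathcal K$.

\section{Preliminary results}

In Sections 2 and 3 we take $\varepsilon=1$. Recall that
\[
-\Da z(x)={\rm p.v.}\!\int K(x-y)(z(y)-z(x))\,dy,\qquad K(h)=c_\alpha|h|^{-1-\alpha}.
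\]
We have $-\Da=\partial_xJ$, where $J$ has the symbol $\hat J(\xi)=i\sgn\xi\,|\xi|^{\alpha-1}$ and the kernel $J(h)=-\frac{c_\alpha}{\alpha}\sgn h\,|h|^{-\alpha}$. The kernel $p_t$ of $e^{-t\Da}$ satisfies
\begin{equation}\label{heat}
p_t(h)\approx t\,(t^{1/\alpha}+|h|)^{-1-\alpha},\quad |\partial_hp_t|\ls \frac{p_t(h)}{t^{1/\alpha}+|h|},\quad \|Jp_t\|_1\ls t^{1/\alpha-1},
\end{equation}
and $\partial_hp_t<0$ for $h>0$. For a solution $u$ we set
\[
v=u_x,\qquad \Phi=A(u)-J,\qquad P=\partial_t+\partial_x\Phi .
\]
Then $u_t=-\Phi v$, and hence $Pv=P\Phi v=0$. Moreover,
\begin{equation}\label{Q}
Q:=[P,\Phi]=A(u)_t+A(u)_x\Phi .
\end{equation}

\begin{lemma}\label{local}
Let $u^*=u_0(-\infty)\in\mathcal K$ and let $\TV u_0$ be small. There is a unique solution on $[0,3]$, with $\TV u(t)\ls\TV u_0$, and it can be continued as long as $\TV u(t)$ stays small. If
\begin{equation}\label{tv}
\TV u(t)\le\delta\quad\text{for }0\le t\le T
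\end{equation}
with $\delta$ small, then $|u-u^*|\le\delta$, and $\|\partial_x^sv(t)\|_1\le C_s\delta$ for $t\in[1,T]$ and all $s$. For $t\in[2,T]$, the fundamental matrix of $P$ between the times $t-1$ and $t$ satisfies $|\partial_x^sG(x,y)|\le C_s\br{x-y}^{-1-\alpha}$.
\end{lemma}

\begin{proof}
This is the usual iteration of Duhamel's formula (cf.\ \cite{DGV}). It uses only the integrability of $\|\partial_xp_t\|_1\ls t^{-1/\alpha}$ at $t=0$ and gains one derivative on each time interval. For the last assertion, run it in $L^1(\br{x-x_0}^{-1-\alpha}dx)$. By \eqref{heat}, convolutions with $p_t$ and $t^{1/\alpha}\partial_xp_t$ are bounded on this space, uniformly in $x_0$ and $t\le1$.
\end{proof}

From now on we assume \eqref{tv}, take $t\in[2,T]$, and write $\lambda_k^*=\lambda_k(u^*)$. Multiplying $r_k$ by $e^g$, where $Dg\cdot r_k=-l_k\cdot(Dr_k\,r_k)$, we may assume that near $u^*$
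\begin{equation}\label{gauge}
l_k\cdot(Dr_k\,r_k)=0,\qquad\text{equivalently}\quad (Dl_k\,r_k)\cdot r_k=0 .
\end{equation}

Fix $\nu$ with $\max\{\alpha-1,2-\alpha\}<\nu<1$. We use the kernels
\[
w_p(h)=2^p\br{2^ph}^{-\alpha}\quad(p=0,1,\dots),\qquad \om(h)=\min\{|h|^{-\nu},|h|^{-\alpha}\},
\]
and the measure $\ob$, which is $\om$ plus the Dirac mass at $0$. Note that $\om*\om\ls\om$ and $\om^2\ls K$. The amount of waves between or near two points is measured by
\[
m(x,y)=\int v^\sharp(q)\,\br{\dist(q,[x,y])}^{1-\alpha}dq\ls\delta .
\]
This function is subadditive, increases with the interval, dominates $v^\sharp(x)$ and $|u(x)-u(y)|$, and satisfies $m(x+h,y+h')\ls\br{|h|+|h'|}\,m(x,y)$.

Let $(\om',\om'')$ be one of the pairs $(\om,\om)$, $(\om,w_0)$, or $(w_p,w_{p'})$ with $p\ge p'$. Then
\[
\om'(x-q)\om''(q-y)\ls\om''(x-y)\big(\om'(x-q)+\om''(q-y)\big).
\]
Since the tail of each kernel beyond $h\ge1$ has mass $\ls h^{1-\alpha}$, we also have $\int\om'(x-q)m(x,q)\,dq\ls m(x,x)$, and the same for $\om''$. Consequently,
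\begin{equation}\label{chain}
\int\om'(x-q)\,\om''(q-y)\big(m(x,q)+m(q,y)\big)dq\ls\om''(x-y)\,m(x,y).
\end{equation}
This remains true if $v^\sharp$ is replaced, in the definition of $m$, by any nonnegative density.

We need two classes of almost diagonal operators (cf.\ \cite{FJ}). Let $\Delta_p$, $p\ge0$, be an inhomogeneous Littlewood--Paley decomposition, and let $B_{pp'}=\Delta_pB\Delta_{p'}$. Define
\[
\|B\|_\cA=\sum_{i\in\mathbb Z}2^{8|i|}\sup_{p-p'=i}\ \sup_{x,y}\frac{|B_{pp'}(x,y)|}{w_{p\wedge p'}(x-y)} .
\]
The norm $\|B\|_\cM$ is defined in the same way, with the denominator $2^{(\alpha-2)(p\wedge p')}w_{p\wedge p'}(x-y)\,m(x,y)$.

\begin{lemma}\label{alg}
i) $\cA$ is a Banach algebra containing the multiplications by functions from $C_b^{10}$. The space $\cM$ is a two-sided module over $\cA$, and $\|B\|_\cA\ls\delta\|B\|_\cM$. For smooth $g$, we have $\|[J,g(u)]\|_\cM\le C_g$.

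ii) Let $\|B\|_\cM,\|B'\|_\cM\le1$. Then $|B(x,y)|\ls\om(x-y)m(x,y)$, the norm of $B$ on $W^{s,1}$ is $\ls\delta$ for $s\le7$, and $\|B1\|_{C^2}\ls\delta$. The absolute values of the blocks of $\partial_xBB'$ have sum $\ls\delta^2|x-y|^{-\alpha}$. For $|x-y|\ge2$ and $|h|\le1/2$,
\[
|(JB)(x,y)|+|h|^{\nu-\alpha}|B(x+h,y)-B(x,y)|\ls\om(x-y)m(x,y).
\]

iii) Let $\mu_0>0$. For real $\mu$ with $|\mu|\ge\mu_0$, the equation $\mu Z-[J,Z]=B$ has a solution, linear in $B$, with $\|Z\|_\cM\le C(\mu_0)\|B\|_\cM$. For complex $\mu$ with $|{\rm Re}\,\mu|\ge\mu_0$, the kernel $g$ of $(\mu+J)^{-1}$ satisfies
\begin{equation}\label{res}
\|g\|_1+\sup_h|h|\br h^{\alpha-1}|g(h)|\le C(\mu_0).
\end{equation}
\end{lemma}

\begin{proof}
i) A block of a product is a sum over an intermediate index $p''$, and we apply \eqref{chain} to each term. If $p''=p\wedge p'-i$ with $i>0$, we lose a factor of at most $2^{i}$, because $w_{p''}\ls2^{(\alpha-1)i}w_{p\wedge p'}$. We also gain the factor $2^{-16i}$. The statement on multiplications is standard.

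The kernel of the commutator is $J(x-y)(g(u(y))-g(u(x)))$. Its part with $|x-y|\ge1/2$ has all derivatives up to order $30$ bounded by $Cw_0m$. Its part with $|x-y|\le1$ equals $|x-y|^{1-\alpha}$ times a smooth function whose derivatives are $\ls v^\sharp(x)$. It is thus a pseudodifferential operator of order $\alpha-2$ with symbol bounds $\ls m(x,x)$. Both parts belong to $\cM$.

ii) Sum the blocks. For the first claim use $\sum_p2^{(\alpha-2)p}w_p\ls\om$. For the kernel bounds which follow, use $w_p(h)\le2^{(1-\alpha)p}|h|^{-\alpha}$, and the fact that $\partial_x$ and $J$ multiply the bound on $B_{pp'}$ by $2^p$ and $2^{(\alpha-1)p}$. For $\partial_xBB'$ and $JB$ the resulting series is $\sum2^{(\alpha-2)p}$. For the increment it is $\sum2^{-p}\min\{1,2^p|h|\}\ls|h|^{\alpha-\nu}$.

iii) We define $Z_{pp'}$ as the convolution in $\R^2$ of $B_{pp'}$ with the function $\Gamma(x,y)$ whose symbol is
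\[
\chi_p(\xi)\chi_{p'}(\eta)\big(\mu-\hat J(\xi)+\hat J(\eta)\big)^{-1}.
\]
Here $\chi_p$ is a slightly enlarged dyadic cutoff. The denominator has modulus at least $\mu_0$, since $\hat J$ is imaginary.

Suppose first that $p,p'\le14$, or $|p-p'|\ge5$, or that we are on the part of the support where $\xi\eta<0$. Then the denominator is $\gtrsim2^{(\alpha-1)\max(p,p')}$, and the symbol obeys product type estimates. Each $\xi$-derivative gains $2^{-p}$ if $p\ge1$, while for $p=0$ the derivative of order $s\ge1$ is $O(|\xi|^{\alpha-1-s})$. The same holds in $\eta$. Hence $|\Gamma(x,y)|\ls w_p(x)w_{p'}(y)$, and \eqref{chain} applies.

In the remaining case put $\ell=2^{(2-\alpha)p}\ge1$ and $\xi'=\xi-\eta$. Then $\hat J(\xi)-\hat J(\eta)=i\xi'\gamma/\ell$, where $\gamma\approx1$ is smooth on the scale $2^p$. In the variables $(\xi',\eta)$, the derivative $\partial_{\xi'}^s\partial_\eta^{s'}$ of the symbol is $O\big(2^{-ps'}\ell\,(\ell+|\xi'|)^{-1-s}\big)$. Therefore
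\[
|\Gamma(x,y)|\ls2^p\br{2^p(x-y)}^{-10}\ \ell\,|\ell x|^{-1/2}\br{\ell x}^{-10}.
\]
Convolution with this function preserves the bound $w_pm$, because $m$ varies slowly.

For $(\mu+J)^{-1}$ we use the same computation with $\eta$ frozen. For the boundedly many $p$ with $2^{(\alpha-1)p}\approx|\mu|$, the block has a kernel $\ls\ell\,|\ell h|^{-1/2}\br{\ell h}^{-10}$ if $p$ is large, and $\ls w_0$ otherwise. The other blocks are $\ls(|\mu|+2^{(\alpha-1)p})^{-1}w_p$. Summation gives \eqref{res}.
\end{proof}

Fix a real number $\zeta_0>\lambda_n^*+1$, and for $k<n$ let $\gamma_k$ be the vertical line halfway between $\lambda_k^*$ and $\lambda_{k+1}^*$. The quantity in \eqref{res} is an algebra norm for convolution. So the Neumann series about $u^*$ shows that
\[
R(\zeta)=(\zeta-\Phi)^{-1}
\]
has a kernel dominated by a function $g(x-y)$ satisfying \eqref{res}, uniformly for $\zeta\in\gamma_k$ and for $\zeta=\zeta_0$. Since $[\partial_x,R]=RA(u)_xR$, the resolvent is bounded on every $W^{s,1}$. From $W^{s+1,1}$ to $W^{s,1}$ its norm is $O(\br\zeta^{-1})$.

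\begin{lemma}\label{diag}
There are columns of operators $V_k=r_k(u)+M_k$, with $\|M_k\|_\cM\ls1$ and $l_k(u)V_k=1$, such that
\[
\Phi V_k=V_k\Phi_k,\qquad\Phi_k=\lambda_k(u)-J+E_k,\qquad E_k=[J,l_k(u)]V_k .
\]
The operator $V=(V_1,\dots,V_n)$ is invertible. The corresponding projections $\Pi_k$ commute with $\Phi$, satisfy $\|\Pi_k-r_kl_k\|_\cM\ls1$, and, with $\Phi_0=\Phi-\zeta_0$,
\begin{equation}\label{cont}
\sum_{j\le k}\Pi_j=\frac1{2\pi i}\int_{\gamma_k}\frac{R(\zeta)\Phi_0}{\zeta-\zeta_0}\,d\zeta,\qquad
\sum_{j\le k}[P,\Pi_j]=\frac1{2\pi i}\int_{\gamma_k}R(\zeta)QR(\zeta)\,d\zeta
\end{equation}
on functions all of whose derivatives are integrable.
\end{lemma}

\begin{proof}
Put $F_{ji}=-l_j[J,r_i]\in\cM$, and look for $M_k=\sum_{j\ne k}r_jZ_j$. The $k$th component of the equation $\Phi V_k=V_k\Phi_k$ gives $E_k=F_{kk}+\sum_iF_{ki}Z_i=[J,l_k]V_k$. The other components read
\[
(\lambda_j^*-\lambda_k^*)Z_j-[J,Z_j]=-F_{jk}-(\lambda_j-\lambda_j^*)Z_j+Z_j(\lambda_k-\lambda_k^*+E_k)-\sum_{i\ne k}F_{ji}Z_i .
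\]
By Lemma \ref{alg}, on a fixed ball of $\cM$ the right hand side has Lipschitz constant $O(\delta)$. So the contraction principle gives $Z_j$, depending continuously on $t$. We invert $V$ by a Neumann series.

On $L^2$, the operator $\Phi_j$ differs from $\lambda_j^*-J$ by $O(\delta)$, and $J$ is skew-adjoint. Its spectrum therefore lies in a thin strip around ${\rm Re}\,\zeta=\lambda_j^*$. The first integrand in \eqref{cont} equals $R(\zeta)-(\zeta-\zeta_0)^{-1}$. In the $j$th diagonal block, we close the contour on the side away from this strip and obtain the identity for $j\le k$ and zero for $j>k$. The second formula follows from $[P,R]=RQR$.
\end{proof}

The last lemma of this section extracts the leading long range part of functions of $\Phi$.

\begin{lemma}\label{far}
Let $F$ be a fixed polynomial of degree at most $3$. Let $B$ be one of the operators $F(\Phi)$, $\Pi_kF(\Phi)$, or $R(\zeta)F(\Phi)$ with $\zeta\in\gamma_k$. Then, uniformly in $\zeta$,
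\[
\Big|Bz(x)-B^1(u(x))\int_{|x-y|>1}J(x-y)z(y)\,dy\Big|\ls\int\big(w_0(x-y)m(x,y)+\br{x-y}^{1-2\alpha}\big)z^\sharp(y)\,dy
\]
for a bounded matrix $B^1$. For $B=\Pi_kF(\Phi)$ we have $B^1=-F'(\lambda_k)\,r_kl_k$.
\end{lemma}

\begin{proof}
Fix $x$, and let a bar denote the operators associated with the constant state $\bar u=u(x)$. The function $\Phi-\bar\Phi=A(u)-A(\bar u)$ and its derivatives are $\ls m(x,q)$ at the point $q$. Moreover, $R-\bar R=R(\Phi-\bar\Phi)\bar R$, and at the point $x$ the difference $\Pi_k-\bar\Pi_k$ acts as an element of $\cM$. Each factor $\Phi$ is dominated by convolution with $w_0$, at the cost of one derivative. The local singularities of the other kernels are integrable and act on slowly varying majorants. So telescoping and \eqref{chain} give
\[
|(B-\bar B)z(x)|\ls\int w_0(x-y)m(x,y)z^\sharp(y)\,dy .
\]

The operator $\bar B$ is a multiplier whose symbol is a smooth function of $\hat J$. Write it as $B^0+B^1\hat J+\mathcal R$. For $|\xi|\le2$ we have $|\partial^s\mathcal R|\ls|\xi|^{2\alpha-2-s}$, so this part of $\mathcal R$ has a kernel $\ls\br h^{1-2\alpha}$. For $|\xi|\ge1$ the derivatives of $\mathcal R$ are $O(|\xi|^3)$, uniformly in $\zeta$. After division by $\br\xi^6$, this part has a bounded, rapidly decaying kernel. Finally, $B^0z(x)$ and the part of $Jz(x)$ with $|x-y|\le1$ are $\ls z^\sharp(x)$.
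\end{proof}

\section{Uniform estimates of the total variation}

The proof of \eqref{bv} is divided into a sequence of lemmata. It involves a small parameter $\theta\in(0,1)$ and a large parameter $\tau>1$, which are chosen at the end. The number $\delta$ in \eqref{tv} is assumed small in terms of both. We write $C_*$ and $\ls_*$ when constants may depend on $\theta$ and $\tau$.

We work with one family $k$ at a time and usually drop the index. Put $P_k=\partial_t+\partial_x\Phi_k$. Let $\hP$ stand for $\Phi-\lambda_k^*$ on vectors and for $\Phi_k-\lambda_k^*$ on scalars. Define
\[
a=l\,\Pi v,\qquad b=l\,\Pi\hP v=\hP a,\qquad c=l\,\Pi\hP^2v=\hP b,\qquad\sigma=P\,\Pi\hP v .
\]
Thus $v=\sum_kV_ka_k$. The equation for $c$ has a source which loses derivatives. We remove it by means of the solution $d\in C([2,T];W^{7,1})$ of
\begin{equation}\label{d}
P_kd+d/\tau=l\,\hP\sigma,\qquad d(2)=c(2).
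\end{equation}
Now let
\[
H=\Big(a,\ \frac b\theta,\ \frac{c-d}\theta,\ \delta e^{-t}\br x^{-2}\Big),\qquad\rho=|H|,\qquad N=\frac H\rho,\qquad\rho_\perp=\sum_{j\ne k}\rho_j .
\]
The last component of $H$ only ensures that $\rho>0$.

Interactions are described by the following quantities, which vanish on travelling waves:
\begin{gather*}
\Omega(x,y)=v(x)\otimes\Phi v(y)-\Phi v(x)\otimes v(y),\\
W_k(x,y)=a(x)b(y)-b(x)a(y),\qquad Y_k(x)=\int_{|x-y|>1}J(x-y)W_k(x,y)\,dy .
\end{gather*}
We measure them, and the crossing of different families, by the functions of time
\begin{gather*}
I_1=\iint\Omega^\sharp\,w_0(x-y)\,m(x,y),\qquad I_2=\iint\Omega^\sharp\,\br{x-y}^{1-2\alpha},\qquad I=I_1+I_2,\\
Y=\sum_k\|Y_k\|_1,\qquad X=\sum_{j\ne k}\int\rho_j\,(\ob*\rho_k)\,dx .
\end{gather*}
In all lemmata of this section we assume \eqref{tv} and
\begin{equation}\label{boot}
\int_2^T(I+X)\,dt\le\delta^{3/2},\qquad\int_2^TY\,dt\le\delta .
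\end{equation}
The norm in $L^1(\R\times(2,T))$ is denoted by $\|\cdot\|$.

Since $W_k=(l\Pi\otimes l\Pi)\Omega$, we have $|W_k|+|\hP_yW_k|\ls(\ob\otimes\ob)*\Omega^\sharp$. So \eqref{chain} gives
\begin{equation}\label{WI}
\iint\om(x-y)\,m(x,y)\big(|W_k|+|\hP_yW_k|\big)\ls I_1 .
\end{equation}
Conversely,
\begin{equation}\label{Om}
\Omega=\sum_{i,j}(V_i\otimes V_j)W_{ij},\qquad W_{kk}=W_k,\qquad|W_{ij}|\ls\rho_i(x)\rho_j(y)\quad(i\ne j).
\end{equation}

\begin{lemma}\label{src}
At every time,
\begin{align}
\|P_ka\|_1+\|P_kb\|_1+\|\sigma\|_1&\ls Y+I+X,\label{s1}\\
\|P_kc+\beta Y_k-l\hP\sigma\|_1&\ls I+X,\label{s2}\\
\|ac-b^2+Y_k\|_1&\ls I+X+\delta\|d\|_1.\label{s3}
\end{align}
\end{lemma}

\begin{proof}
Let $B$ be as in Lemma \ref{far}, and apply that lemma to $\Omega(x,\cdot)$. In the main term use \eqref{Om}, and replace $V_i\otimes V_j$ by $r_i(u(x))\otimes r_j(u(x))$. By \eqref{chain} and \eqref{WI}, this costs $C(I_1+X)$ in $L^1$. Since $B$ commutes with $\Phi$, we obtain
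\begin{equation}\label{trace}
u_t\otimes Bv+v\otimes\Phi Bv=(B_y\Omega)(x,x)=\sum_j(r_j\otimes B^1r_j)\,Y_j+O_{L^1}(I+X).
\end{equation}
By \eqref{Q}, $QBv$ is $D^2f$ applied to the left hand side. Hence $\|QBv\|_1\ls Y+I+X$.

Let $z=v$ or $z=\hP v$, so that $Pz=0$. In the second formula of \eqref{cont}, expand the inner resolvent as
\[
R=(\zeta-\zeta_0)^{-1}+(\zeta-\zeta_0)^{-2}(\Phi_0+R\Phi_0^2).
\]
By the first formula, the first term contributes $\sum_{j\le k}\Pi_j\Phi_0^{-1}Qz$. The other terms give absolutely convergent integrals. As $R$ and $\Pi_j$ are bounded on $L^1$, we get $\|P\Pi z\|_1\ls Y+I+X$.

If $z$ lies in the range of $\Pi$, then $z=V_k\,lz$, and so
\[
P_k(lz)=lPz+l_tz+l_x\Phi z .
\]
Take $z=\Pi\hP^sv$ with $s=0,1,2$. The last two terms are $Dl$ applied to \eqref{trace}, where $B^1$ is a multiple of $r_kl_k$. By \eqref{gauge}, they are $O_{L^1}(I+X)$. This proves \eqref{s1}.

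Next, $P\Pi\hP^2v=\hP\sigma+Q\Pi\hP v$. For $B=\Pi\hP$ we have $B^1=-r_kl_k$, and $l\,D^2f(r,r)=\beta$. This gives \eqref{s2}. Applying $l\otimes l$ to \eqref{trace} with the same $B$, we find
\[
(lv)\,c-(l\hP v)\,b=-Y_k+O_{L^1}(I+X).
\]
Since $|lv-a|+|l\hP v-b|\ls\om*\rho_\perp$ and $|b|+|c|\ls\rho+|d|$, we obtain \eqref{s3}.
\end{proof}

\begin{lemma}\label{lemd}
We have $\|d(t)\|_1+\|d(t)\|_\infty\ls\delta$ and $\|d\|\ls\tau^{1/\alpha}\delta$. Consequently,
\begin{equation}\label{Hb}
\|\rho(t)\|_1+\|\rho(t)\|_\infty+\|P_kH\|\ls\delta/\theta .
\end{equation}
\end{lemma}

\begin{proof}
Write Duhamel's formula for \eqref{d} with the kernel $e^{-t/\tau}p_t(x-\lambda^*t)$, and treat $\partial_x(\lambda-\lambda^*+E)d$ as a source. In each of the norms considered, this term contributes at most $C\tau\delta$ times the norm of $d$, and is absorbed.

The coefficients of $Q$ are $O(\delta)$, so \eqref{cont} gives $\|\sigma(t)\|_{W^{2,1}}\ls\delta^2$. The first estimate follows. For the second one, note that $l\hP z=-J(lz)+O_{L^1}(\delta\|z\|_1)$. We apply this to $z=\sigma$ and to $z=\Pi\hP v(2)$, both of which have norm $\ls\delta$ by \eqref{s1} and \eqref{boot}. By \eqref{heat},
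\[
\|d\|\ls\delta\int_0^\infty e^{-t/\tau}(t^{1/\alpha-1}+\delta)\,dt\ls\tau^{1/\alpha}\delta .
\]
Finally, by \eqref{s2} and \eqref{d},
\begin{equation}\label{cd}
P_k(c-d)=-\beta Y_k+d/\tau+O_{L^1}(I+X),
\end{equation}
and \eqref{Hb} follows from \eqref{s1} and \eqref{boot}.
\end{proof}

The operator $P_k$ equals $\partial_t+\partial_x\lambda+\Da-\kappa$, where $\kappa=-\partial_xE$. It does not preserve positivity, but the next lemma shows that it nearly does.

\begin{lemma}\label{kap}
The following pointwise estimates hold:
\begin{align}
|\lambda_x-\beta a|&\ls\ob*(\rho_\perp+\delta|a|),\qquad|\kappa1|\ls\ob*(\rho_\perp+\delta\rho),\label{k1}\\
|E(x,y)|&\ls\delta\,\om(x-y)m(x,y)+|x-y|^{-\alpha}\int_{[x,y]}\rho_\perp,\label{k2}\\
|\kappa(x,y)|&\ls\delta K(x-y)+\om(x-y)\,(\ob*\rho_\perp)(x)+\int\varpi(q,x,y)\rho(q)\,dq.\label{k3}
\end{align}
Here $\varpi\ge0$ is supported in $\{|q-x|<|x-y|\}$, and
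\begin{equation}\label{vp}
\varpi\ls\delta\,\ob(x-q)\,\om(x-y),\qquad\int\varpi\,dx\ls\om(q-y)\,m(q,y).
\end{equation}
For bounded Lipschitz $z$, we have $\kappa z(x)=\int\kappa(x,y)(z(y)-z(x))\,dy+(\kappa1)(x)z(x)$.
\end{lemma}

\begin{proof}
From $v=\sum V_ja_j$ we get
\begin{equation}\label{va}
|v-ra|(x)\ls\rho_\perp(x)+\sum_j\int\om(x-q)m(x,q)|a_j(q)|\,dq .
\end{equation}
This gives the first part of \eqref{k1}. By \eqref{gauge}, $|l_xr|$ obeys the same bound \eqref{va}. Similarly, $Jv=Av-\Phi v$ is a multiple of $r$ of size $O(\rho)$, up to an error $\ls\ob*(\rho_\perp+\delta\rho)$. For smooth $g$ we have $-\Da g(u)=Dg\,Jv+O(\delta\,\om*|v|)$. Therefore, again by \eqref{gauge},
\begin{equation}\label{Ll}
|v|+|\Da l|\ls\ob*(\rho+\rho_\perp),\qquad|l\,\Da r|\ls\ob*(\rho_\perp+\delta\rho).
\end{equation}

Write $E=[J,l]r+[J,l]M$. The first part has the kernel $J(x-y)(1-l(x)r(y))$, and
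\[
|1-l(x)r(y)|\ls\int_{[x,y]}(|l_xr|+\delta|v|).
\]
The second part has norm $\ls\delta$ in $\cM$. This proves \eqref{k2}. The formula for $\kappa z$ follows by differentiating the first part under the integral, and from Lemma \ref{alg}\,ii) for the second.

We shall use the identity
\begin{equation}\label{prod}
\partial_x[l,J]Z=l_xJZ+(\Da l)Z-\int K(x-x')\big(l(x')-l(x)\big)\big(Z(x')-Z(x)\big)dx' .
\end{equation}
We have $\kappa1=l_xJr-l\,\Da r+\partial_x[l,J]M1$. So \eqref{Ll}, \eqref{prod} and $\|M1\|_{C^2}\ls\delta$ complete the proof of \eqref{k1}.

For $|x-y|\le2$, both parts of $\kappa$ are $\ls\delta|x-y|^{-\alpha}\ls\delta K$. Let $|x-y|>2$. The first part is bounded by
\[
C\delta K(x-y)+C\om(x-y)\big(|l_xr|(x)+|v(x)|\,m(x,y)\big).
\]
For the second part we use \eqref{prod} with $Z=M(\cdot,y)$, together with Lemma \ref{alg}\,ii). The first two terms, and the integral over $|x'-x|\le1/2$, are $\ls\om(x-y)m(x,y)\,\ob*(\rho+\rho_\perp)(x)$. The values $Z(x')$ with $|x'-x|>|x-y|/2$ contribute $O(\delta K)$. In what remains, the values of $Z$ are $\ls\om(x-y)(m(x,y)+m(x,x'))$, and $|l(x')-l(x)|\ls\int_{[x,x']}|v|$.

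To collect these terms, put
\[
m^*(x,q)=m(x,x)+\int v^\sharp(q')\Big(1+\frac{|q'-x|}{|q-x|}\Big)^{-\alpha}dq'\ls\delta .
\]
Since $m(x,x')\ls m(x,x)+\int_{|q'-x|<2|x'-x|}v^\sharp$, we have $m\ls m^*$ and
\[
\int_{|x'-x|>\max\{|q-x|,1/2\}}K(x-x')\,m(x,x')\,dx'\ls\om(x-q)\,m^*(x,q).
\]
The integral of $\om(x-q)m^*(x,q)$ in $q$ is $\ls m(x,x)$, and its integral in $x$ is $\ls m(q,q)$. Both bounds follow from $\int\om(h)(1+s/|h|)^{-\alpha}dh\ls\br s^{1-\alpha}$. Moreover, $m^*$ is increasing and doubling in $|q-x|$. Hence the bound $\om m^*$ is preserved by a further convolution with $\ob$ in $q$.

Together with \eqref{va} and \eqref{Ll}, this gives \eqref{k3} with
\[
\varpi=\ob(x-q)\,\om(x-y)\big(m(x,y)+m^*(x,q)\big).
\]
The region $|q-x|\ge|x-y|$ contributes $\ls\delta\|\rho\|_1\om(x-y)^2\ls\delta K$, so it can be removed from $\varpi$. On the remaining region $\om(x-y)\ls\om(q-y)$, and \eqref{vp} follows.
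\end{proof}

Let $\Xi$ be positively homogeneous of degree one and smooth away from the origin. For a nonvanishing function $Z$, Lemma \ref{kap} yields the Kato type identity
\begin{equation}\label{kato}
P_k\Xi(Z)=\Xi'(Z)P_kZ-\int\big(K(x-y)+\kappa(x,y)\big)\cB(x,y)\,dy,
\end{equation}
where $\cB(x,y)=\Xi(Z(y))-\Xi'(Z(x))Z(y)$. By the usual approximation, \eqref{kato} holds with ``$\le$'', in the sense of distributions, for $\Xi=|z|$ and $\Xi=z^+$ and any smooth bounded scalar $z$. Here $\Xi'(0)=0$. For $\Xi=|z|$, we have $\cB\approx|z(y)|$ if $\sgn z(x)\ne\sgn z(y)$, and $\cB=0$ otherwise.

The next two lemmata are nonlocal versions of the length and transversal estimates of \cite{BB}. Put
\[
D(t)=\iint K(x-y)\,\rho(y)\,|N(x)-N(y)|^2 .
\]

\begin{lemma}\label{len}
We have $\int_2^TD\,dt\ls\delta/\theta$, and $\|P_k\Xi(H)\|\le C_\Xi\,\delta/\theta$ for every $\Xi$ as in \eqref{kato}. Moreover,
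\begin{equation}\label{ang}
\iint\om(x-y)\rho(x)\rho(y)|N(x)-N(y)|^2\ls\frac\delta\theta\,D .
\end{equation}
\end{lemma}

\begin{proof}
For $|x-y|\le1$, inequality \eqref{ang} follows from $\om\ls K$ and \eqref{Hb}. For $|x-y|>1$, use
\[
|N(x)-N(y)|^2\le2|N(q)-N(x)|^2+2|N(q)-N(y)|^2
\]
and average over $q$ in the middle third of $[x,y]$. There $\om(x-y)/|x-y|$ is comparable to both $K(q-x)$ and $K(q-y)$.

For $\Xi=|H|$ we have $\cB=\frac12\rho(y)|N(x)-N(y)|^2$. We claim that
\begin{equation}\label{kB}
\iint|\kappa|\,\cB\ls\delta D+X .
\end{equation}
Only the term with $\varpi$ needs comment, and we split $|N(x)-N(y)|^2$ at the point $q$ as above. The part with $|N(q)-N(y)|^2$ is estimated by \eqref{vp} and \eqref{ang}. In the other part we use $\om(x-q)\om(x-y)\ls K(x-q)$ on the support of $\varpi$, and integrate $\rho(y)$.

Integrating \eqref{kato} and using \eqref{Hb} and \eqref{kB}, we obtain the bound on $D$. For a general $\Xi$, Taylor's formula gives $|\cB|\le C_\Xi\,\rho(y)|N(x)-N(y)|^2$, and we use \eqref{kato} and \eqref{kB} again.
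\end{proof}

\begin{lemma}\label{trans}
We have $\int_2^TX\,dt\ls_*\delta^2$. If $j\ne k$ and $s-\lambda_k^*=O(\delta)$, then for all $x_0$ and $L\ge1$
\begin{equation}\label{line}
\int_2^T\!\!\int_{|x-x_0-st|<L}\rho_j\,dx\,dt\ls_*\delta L .
\end{equation}
\end{lemma}

\begin{proof}
Extend $\rho_j$ by zero outside $[2,T]$. Then $P_j\rho_j$ is a measure of mass $\ls_*\delta$. Let $\psi$ be a bounded primitive of $w_0(\cdot/L_0)$. We have $|\Da\psi|\ls L_0^{1-\alpha}\psi'$ and $\om*\psi'\le C(L_0)\psi'$. Fix $L_0$ large, and differentiate
\[
\iint\psi(x-y-h)\,\rho_j(x,t+t')\,\rho_k(y,t)\,dx\,dy
\]
in $t$. The term $(\lambda_j-\lambda_k)\psi'$ has a sign, and it dominates the terms coming from $\Da$, $E_j$ and $E_k$. Hence the function
\[
\Theta(h,t')=\iint\rho_j(x+h,t+t')\,\rho_k(x,t)\,dx\,dt
\]
satisfies $w_0*\Theta(\cdot,t')\ls_*\delta^2$, uniformly in $h$ and $t'$. Replacing $\rho_k$ by the Dirac mass on the line $y=x_0+st$, the same computation gives \eqref{line}.

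Next, let $\mathcal G=e^{-t}p_t(x-\lambda_j^*t)$ for $t>0$. Duhamel's formula gives, with space-time convolutions,
\[
\rho_j\le\mathcal G*\rho_j+\mathcal G*|P_j\rho_j|+C\delta\,|\mathcal G_x|*(\ob*\rho_j).
\]
We insert this in $\Theta$ and use $p_t\ls(t^{-1/\alpha}+t)w_0$ and $\|\rho_k\|_\infty\ls_*\delta$. This gives $\sup\Theta\le C_*\delta^2+C\delta\sup\Theta$. Since $\sup\Theta<\infty$, the bound on $X$ follows.
\end{proof}

Let $H'$ consist of the last three components of $H$, and let $G_\pm=\{x:\pm a\ge|H'|\}$. On these sets $\rho\ls|a|$. We call a pair of points \emph{good} if both lie in $G_+$ or both lie in $G_-$. Define $\cN(t)$ as the integral of $\ob(x-y)\rho(x)\rho(y)$ over all pairs which are not good.

\begin{lemma}\label{bad}
We have $\int_2^T\cN\,dt\ls_*\delta^2$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function of $N$ with values in $[0,1]$, equal to $1$ for $|H'|\ge|a|/2$ and to $0$ for $|H'|\le|a|/4$. Then $\chi\rho\ls\chi|H'|$. Multiply the identity $b=(\lambda-\lambda^*-J+E)a$ by $\chi^2b$. Since $J$ is odd,
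\[
\Big|\int\chi^2b\,Ja\Big|=\frac12\Big|\iint J(x-y)\big[\chi^2b(x)\,a(y)-\chi^2b(y)\,a(x)\big]\Big| .
\]
The bracket is $\ls\rho(x)\rho(y)(\chi(x)+\chi(y))|N(x)-N(y)|$. As $J(h)^2/K(h)\approx|h|^{1-\alpha}$, the Cauchy--Schwarz inequality bounds the integral by $C_*\|\chi\rho\|_2(\delta D)^{1/2}$. In the term with $E$ we use $|E|\ls\delta\om$ and $\chi(x)\le\chi(y)+C|N(x)-N(y)|$. We obtain
\[
\|\chi b\|_2^2\ls_*\delta\|\chi\rho\|_2^2+\|\chi\rho\|_2(\delta D)^{1/2}.
\]
The identity $c-d=\hP b-d$ gives the same bound for $\|\chi(c-d)\|_2^2$, with the additional term $\|\chi\rho\|_2\|d\|_2$. By Lemmata \ref{lemd} and \ref{len}, we conclude that $\int_2^T\|\chi\rho\|_2^2\,dt\ls_*\delta^2$.

If a pair is not good, then either $\chi=1$ at both points or $|N(x)-N(y)|\gtrsim1$. We use Young's inequality in the first case and \eqref{ang} in the second.
\end{proof}

\begin{lemma}\label{lin}
Let $z=s_1a+s_2b$ with constants satisfying $s_1^2+s_2^2=1$, and let $\cB$ correspond to $\Xi=|z|$. Then
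\[
\iint|\kappa|\,\cB\ls\delta\iint K\cB+I+X+\cN .
\]
\end{lemma}

\begin{proof}
By \eqref{k3} and \eqref{vp}, it suffices to estimate the integral of $\varpi\,|a(q)|\,|z(y)|$ over triples for which $(q,y)$ is good and $\sgn z(x)\ne\sgn z(y)$. We have
\[
a(q)z(y)-a(y)z(q)=s_2W_k(q,y),
\]
and $a(q)$, $a(y)$ have the same sign. If $\sgn z(q)\ne\sgn z(y)$, then $|a(q)z(y)|\le|W_k(q,y)|$. Otherwise,
\[
|a(q)z(y)|\le|W_k(q,y)|+|a(y)|\,\cB(x,q).
\]
The terms with $W_k$ contribute $O(I_1)$, by \eqref{vp} and \eqref{WI}. In the last term we use $\varpi\ls\delta K(x-q)$ and integrate $|a(y)|$.
\end{proof}

Genuine nonlinearity enters in the three remaining lemmata. The first one replaces the estimate $u_x\le1/t$ of \cite{KMX}.

\begin{lemma}\label{rar}
There are a constant $c_0>0$ and a function $g(t)\ge0$ with $\int_2^Tg\,dt\ls_*\delta$ such that, for all $s>0$,
\begin{equation}\label{ole}
\frac d{dt}\|(a-s)^+\|_1+c_0\,s\int_{a>s}a\,dx\le g(t).
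\end{equation}
Moreover,
\begin{equation}\label{cub}
\int_2^T\!\!\iint a^+(x)a^+(y)\Big(|x-y|^{1-\alpha}a^+(x)+\om(x-y)\int_{[x,y]}a^+\Big)dx\,dy\,dt\ls_*\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=a-s$, so that $P_kz=P_ka-s(\lambda_x-\kappa1)$. We apply \eqref{kato} to $z^+$. Now $\cB=z^+(y)$ if $z(x)\le0$, and $\cB=z^-(y)\le s+a^-(y)$ if $z(x)>0$. Note that $s\le\rho$ on $\{z>0\}$. With $\mathcal Z=s\int_{z>0}a$, estimates \eqref{k1} and \eqref{k3} give
\[
\frac d{dt}\|z^+\|_1+\mathcal Z\min\beta+\frac12\iint K\cB\ls\|P_ka\|_1+X+\delta s\int_{z>0}\ob*\rho+\iiint\varpi\,\rho(q)\,\cB(x,y).
\]

In the third term on the right, pairs which are not good contribute $O(\cN)$. For good pairs we have $q\in G_+$, so that $\rho(q)\ls s+z^+(q)$, and they contribute $O(\delta\mathcal Z)$.

In the last term, the summand $s$ in the bound for $\cB$ reproduces the third term. In the rest, pairs $(q,y)$ which are not good contribute $O(\cN)$. Let $(q,y)$ be good. If $z(x)\le0$ and $z(y)>0$, then $\rho(q)\ls s+\cB(x,q)$. If $z(x)>0$ and $a(y)<0$, then $\rho(q)\ls a^-(q)\le\cB(x,q)$. As in Lemma \ref{lin}, these cases contribute $O(\delta\mathcal Z+\delta\iint K\cB)$. This proves \eqref{ole} with $g=C(\|P_ka\|_1+X+\cN)$.

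It follows that $\int_2^T\int_{a>s}a\ls_*\delta/s$. We multiply by $s^{\alpha-1}$ and integrate over $0<s<C\delta$, which gives $\int_2^T\int(a^+)^{1+\alpha}\ls_*\delta^\alpha$. Let $a^\star$ be the Hardy--Littlewood maximal function of $a^+$. The bracket in \eqref{cub} is $\ls|x-y|^{1-\alpha}a^\star(x)$. Splitting the integral at the distance $\delta/a^\star(x)$, we find
\[
\int|x-y|^{1-\alpha}a^+(y)\,dy\ls\delta^{2-\alpha}a^\star(x)^{\alpha-1}.
\]
The maximal inequality in $L^{1+\alpha}$ now yields \eqref{cub}.
\end{proof}

\begin{lemma}\label{area}
We have $\int_2^TI\,dt\ls_*\delta^2$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{Zk}
\int_2^T\!\!\iint|W_k|\,w_0(x-y)\Big(\br{x-y}^{1-\alpha}+\int_{[x,y]}|a|\Big)dx\,dy\,dt\ls_*\delta^2 .
\end{equation}
Let $\gamma=2-2/\alpha$ and
\[
\varphi(h)=1+\int_0^\infty\big(p_t(0)-p_t(h)\big)(1+t)^{-\gamma}dt .
\]
By \eqref{heat}, $\varphi$ is even, bounded, and increasing in $|h|$. It satisfies $|\varphi'|\ls\om$, and $|\varphi'|\gtrsim w_0$ for $|h|\ge1$. Integrating by parts in $t$, we see that $-\Da\varphi$ is the Dirac mass at $0$ minus the function
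\[
\psi(h)=\gamma\int_0^\infty p_t(h)(1+t)^{-\gamma-1}dt\gtrsim\br h^{1-2\alpha}.
\]

The function $W_k$ solves the equation with the operator $\partial_t+\partial_x\Phi_{k,x}+\partial_y\Phi_{k,y}$ and a source of $L^1$ norm $\ls\delta(\|P_ka\|_1+\|P_kb\|_1)$. We apply \eqref{kato} in each variable and test with $\varphi(x-y)$. The Dirac mass does not contribute, because $W_k(x,x)=0$. For fixed $y$, the function $W_k(\cdot,y)$ is a linear combination of $a$ and $b$ with coefficients $b(y)$ and $-a(y)$, so Lemma \ref{lin} controls the terms $\kappa\cB$. We arrive at
\begin{align*}
\frac d{dt}\iint\varphi|W_k|+2\iint\psi|W_k|\le{}&\iint|W_k|\,|\varphi'|\int_{[x,y]}\lambda_x+C\delta(Y+I+X+\cN)\\
&+C\iint|W_k(x,y)|\int|E(x',x)|\,\om(x'-y)\,dx' .
\end{align*}

In the first term on the right, \eqref{k1} gives
\[
\lambda_x\le-\beta|a|+Ca^++C\,\ob*(\rho_\perp+\delta|a|).
\]
The term $-\beta|a|$ is the one we want. The term $\delta\,\ob*|a|$ has integral $\ls\delta m(x,y)$ over $[x,y]$, and so contributes $O(\delta I_1)$. For the other two we use $|W_k|\ls\rho(x)\rho(y)$, and $\om(x-y)\le\min\{\om(x-q),\om(q-y)\}$ for $q\in[x,y]$. Then $\rho_\perp$ contributes at most $C_*\delta X$. The term $a^+(q)$ contributes at most $C_*\delta\cN$, except when $x,q,y\in G_+$, and that case is covered by \eqref{cub}.

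In the term with $E$ we use \eqref{k2}. Its first part gives $O(\delta I_1)$, by \eqref{chain} and \eqref{WI}. Its second part gives at most $C_*\delta X$, since
\[
\int_{|x'-x|>|q-x|}|x'-x|^{-\alpha}(\om*\rho)(x')\,dx'\ls_*\delta\,\om(q-x).
\]
Integration in time proves \eqref{Zk}.

We now pass to $I$. On $[2,3]$ we have $I\ls\delta^2$. Let $t\ge3$, and let all quantities on the right hand sides below be taken at time $t-1$. Both $v$ and $\Phi v$ solve $Pz=0$. So Lemma \ref{local} bounds $v^\sharp(t)$ and $\Omega^\sharp(t)$ by the convolutions of $|v|$ and $|\Omega|$ with $\br\cdot^{-1-\alpha}$ in each variable. In particular,
\[
m(x,y)\big|_t\ls\tilde m(x,y):=\sum_j\int|a_j(q)|\,\br{\dist(q,[x,y])}^{1-\alpha}dq .
\]
Convolution with $\br\cdot^{-1-\alpha}$ preserves the bound $\br\cdot^{1-2\alpha}$. Hence \eqref{Om}, \eqref{chain} and \eqref{WI} give
\[
I_1(t)\ls\sum_k\iint|W_k|\,w_0\,\tilde m+X,\qquad I_2(t)\ls\sum_k\iint|W_k|\br{x-y}^{1-2\alpha}+I_1+X .
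\]

It remains to compare $\iint|W_k|w_0\tilde m$ with \eqref{Zk}. Points $q$ with $\dist(q,[x,y])>\br{x-y}$ give the weight $\delta\br{x-y}^{1-2\alpha}$. For the other points $w_0(x-y)\ls w_0(q-x)$, so the families $j\ne k$ contribute at most $C_*\delta X$. For $j=k$, the points $q\in[x,y]$ appear in \eqref{Zk}. By symmetry, we are left with the case in which $x$ lies between $q$ and $y$. Here we use the Pl\"ucker inequality
\[
|a(q)|\,|W_k(x,y)|\le|a(x)|\,|W_k(q,y)|+|a(y)|\,|W_k(q,x)| .
\]
The first term carries a weight $\ls w_0(q-y)$, with $x\in[q,y]$. The second carries a weight $\ls\br{q-x}^{1-2\alpha}$. Both are controlled by \eqref{Zk}. Lemma \ref{trans} completes the proof, first for $I_1$ and then for $I_2$.
\end{proof}

\begin{lemma}\label{swept}
We have $\int_2^TY\,dt\le C(\theta+\tau^{1/\alpha-1})\,\delta+C_*\delta^{3/2}$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be a smooth function of $N$ which equals $1$ on $G_+\cup G_-$ and vanishes near $a=0$. Put
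\[
\Psi=\chi_0\,b^2/a,\qquad e=c-d-\Psi .
\]
Then $\Psi=\theta^2\,\Xi(H)$, where $\Xi$ does not depend on $\theta$. By \eqref{Hb} and Lemma \ref{len}, we have $\|\Psi(2)\|_1+\|P_k\Psi\|\ls\theta\delta$.

The function $ae-(ac-b^2)+ad$ vanishes on $G_+\cup G_-$ and is $O(\rho^2)$ elsewhere. Hence \eqref{s3} and Lemmata \ref{lemd} and \ref{bad} give
\begin{equation}\label{Ye}
\|Y_k+ae\|\ls_*\delta^{3/2}.
\end{equation}
Inserting this in \eqref{cd}, we obtain the key relation
\begin{equation}\label{key}
P_ke=\beta a\,e+\mathcal E,\qquad\|e(2)\|_1+\|\mathcal E\|\le C(\theta+\tau^{1/\alpha-1})\delta+C_*\delta^{3/2}.
\end{equation}
Thus compression damps $e$. Applying \eqref{kato} to $|e|$ and using \eqref{k3}, \eqref{vp} and $|e|\ls\rho$, we get
\begin{equation}\label{good}
\|\beta ae\|\le\|e(2)\|_1+\|\mathcal E\|+2\|\beta a^+e\|+C\int_2^T\Big(X+\iint\om(q-y)m(q,y)\rho(q)|e(y)|\Big)dt .
\end{equation}

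For a good pair $(q,y)$ we have $|b/a|(y)\le1$ and
\[
a(q)e(y)=\hP_yW_k(q,y)-\frac{b(y)}{a(y)}\,W_k(q,y)-a(q)d(y).
\]
So, by \eqref{WI}, the double integral in \eqref{good} is $\ls I_1+\cN+\delta\|d\|_1$.

By \eqref{Ye}, the term $\|\beta a^+e\|$ is bounded by $C_*\delta^{3/2}$ plus a constant times the integral of $|Y_k|$ over $\{a>0\}$. Since $|W_k|\ls\rho(x)\rho(y)|N(x)-N(y)|$, at each time
\begin{align*}
\int_{a>0}|Y_k|&\ls\cN+\iint\om(x-y)\,a^+(x)a^+(y)\,|N(x)-N(y)|\\
&\ls\cN+D^{1/2}\Big(\iint|x-y|^{1-\alpha}a^+(x)^2a^+(y)\Big)^{1/2}.
\end{align*}
By Lemma \ref{len} and \eqref{cub}, the time integral of this is $\ls_*\delta^{3/2}$. The lemma now follows from \eqref{Ye}, \eqref{key} and \eqref{good}.
\end{proof}

\noindent{\it Proof of estimate \eqref{bv}.}
Assume \eqref{tv}. We choose $\theta$ small, $\tau$ large, and then $\delta$ small. The inequalities \eqref{boot} hold on a short interval. On any interval where they hold, Lemmata \ref{trans}, \ref{area} and \ref{swept} improve them by the factor $1/2$. By continuity, they hold on $[2,T]$.

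Now apply \eqref{kato} to $|a_k|$, and use \eqref{s1} and Lemma \ref{lin}. We obtain
\begin{align*}
\TV u(t)\ls\sum_k\|a_k(t)\|_1&\ls\TV u(2)+\int_2^T\Big(Y+I+X+\sum_k\cN_k\Big)dt\\
&\ls\TV u_0+(\theta+\tau^{1/\alpha-1})\delta+C_*\delta^{3/2}.
\end{align*}
With a suitable choice of $\theta$, $\tau$ and the bound on $\delta$, this reads $\TV u(t)\le C_0\TV u_0+\delta/4$ on $[0,T]$. Take $\delta=4C_0\TV u_0$. Then \eqref{tv} implies $\TV u(t)\le\delta/2$ on $[0,T]$. By Lemma \ref{local} and continuity, the solution is global and \eqref{tv} holds for all $T$. The case of general $\varepsilon$ follows from \eqref{scale}. \hfill$\Box$

\medskip
In particular, all estimates of this section hold with $T=\infty$.

\section{Convergence toward entropy solutions and Riemann waves}

The limit is identified by the following known result.

\begin{theorem}[\cite{BB}, {\cite[Thm.~1.1]{BDL}}]\label{uniq}
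System \eqref{hyp} generates a Lipschitz semigroup $S_t$ of weak solutions, defined on a domain containing all functions which satisfy \eqref{small} with a sufficiently small constant. Let $u$ be a weak solution with values in this domain, continuous in time for the $L^1$ distance. If all approximate jumps of $u$ satisfy the Liu admissibility condition, then $u(t)=S_tu(0)$.
\end{theorem}

In \cite{BDL} the statement is written for integrable solutions. The proof estimates only the integrable differences $u(t+h)-S_hu(t)$, by local comparisons. It therefore applies unchanged to functions with arbitrary limits at infinity, which is the setting of \cite{BB}. We also recall \cite{La} that a small discontinuity $(u_l,u_r)$ of a genuinely nonlinear $k$th field is admissible if and only if $\lambda_k(u_r)\le\lambda_k(u_l)$.

\begin{lemma}\label{test}
Let $\varepsilon=1$, let $0\le\psi\in C_c^\infty(-1,1)$, and put $\psi_L=\psi((x-x_0)/L)$. As $L\to\infty$, uniformly in $x_0$, in $t\ge2$, and in the data satisfying \eqref{small},
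\begin{align}
\int\psi_L\,\lambda_k(u)_x&\le C\int\psi_L\Big(a_k^++\sum_{j\ne k}\rho_j\Big)+o(1),\label{t1}\\
\int\psi_L|u_x|&\le C\Big|\int\psi_Lu_x\Big|+C\sum_k\int\psi_La_k^++o(1).\label{t2}
\end{align}
\end{lemma}

\begin{proof}
The function $\om*\psi_L-\|\om\|_1\psi_L$ tends to zero uniformly. Hence \eqref{t1} follows from \eqref{k1} and $\beta a+C\delta|a|\le Ca^+$. For \eqref{t2}, we use
\[
l_k(u^*)v=a_k+O\Big(\delta\sum_j\ob*|a_j|\Big),\qquad|a_k|=2a_k^+-a_k,
\]
and absorb the terms of order $\delta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{th1}.}
Estimate \eqref{time} follows from \eqref{bv} and Duhamel's formula, because $\int|h|\,p_t(h)\,dh\ls t^{1/\alpha}$. By Helly's theorem, every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon$ converges in $L^1_{loc}$, locally uniformly in time. The limit $u$ is a weak solution of \eqref{hyp} with datum $u_0$. It has small total variation and is Lipschitz in time for the $L^1$ distance. By Theorem \ref{uniq}, it suffices to show that its approximate jumps are admissible.

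Consider an approximate jump at a positive time, with states $u_l,u_r$ and speed $s_0$. By the Rankine--Hugoniot condition, it belongs to some family $k$, and $s_0=\lambda_k^*+O(\delta)$. We blow up at this point, and use \eqref{scale} and a diagonal argument. This gives solutions $u^i$ with $\varepsilon=1$, points $(x_i,t_i)$ with $t_i\ge2$, and scales $L_i\to\infty$, such that $u^i(x_i+L_ix,t_i+L_it)$ converges to the exact jump in $L^1_{loc}(\R\times[0,1])$.

Let $\eta\in(0,1)$. We apply \eqref{t1} to $u^i$ with $\psi(0)=1$, $L=\eta L_i$ and $x_0=x_i+s_0(t-t_i)$, and average over $t\in(t_i,t_i+L_i)$. The left hand side tends to $\lambda_k(u_r)-\lambda_k(u_l)$. On the right, we use \eqref{line} for $\rho_j$, and we use \eqref{ole} together with $a^+\le s+a\mathbf 1_{a>s}$. The result is at most
\[
C_*\Big(s\eta L_i+\frac\delta{sL_i}+\delta\eta\Big)+o(1).
\]
Choose $s=1/(L_i\sqrt\eta)$, and let first $i\to\infty$ and then $\eta\to0$. We obtain $\lambda_k(u_r)\le\lambda_k(u_l)$.

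Hence $u(t)=S_tu_0$, and the whole family converges. All estimates are uniform under \eqref{small}, so the data may depend on $\varepsilon$. \hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{th2}.}
We may take $\varepsilon=1$. Let $t_i\to\infty$ and $x_i/t_i\in F$. After passing to a subsequence, $x_i/t_i\to\xi\in[-\infty,\infty]$. It suffices to show that $u(x_i,t_i)\to U(\xi)$.

The functions $u(x_i+t_ix,t_it)$ solve \eqref{eq} with $\varepsilon=t_i^{1-\alpha}$. Their data converge to the Riemann step located at $-\xi$, or to a constant if $\xi$ is infinite. By Theorem \ref{th1},
\begin{equation}\label{l1}
u(x_i+t_ix,t_i)\to U(\xi+x)\quad\text{in }L^1_{loc}(\R),
\end{equation}
and the limit is continuous at $x=0$.

By \eqref{ole}, for every $s>0$ there is a time in $(t_i/2,t_i)$ at which $\|(a_k-s)^+\|_1\ls_*\delta/(st_i)$. Using \eqref{ole} once more, we get
\[
\|(a_k(t_i)-s)^+\|_1\ls_*\frac\delta{st_i}+\int_{t_i/2}^\infty g\,dt .
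\]
Let $\psi=1$ on $[-1/2,1/2]$, and take $x_0=x_i$, $L=\eta t_i$ and $s=1/(t_i\sqrt\eta)$. Then $\int\psi_La_k^+(t_i)\ls_*\sqrt\eta+o(1)$. Therefore \eqref{t2} and \eqref{l1} give
\[
\limsup_{i\to\infty}\int_{|x-x_i|<\eta t_i/2}|u_x(x,t_i)|\,dx\ls_*\sqrt\eta+\operatorname*{osc}_{|x|<\eta}U(\xi+x).
\]
The right hand side tends to $0$ with $\eta$. Together with \eqref{l1}, this shows that $u(x_i,t_i)\to U(\xi)$. \hfill$\Box$

\section{Additional comments and possible generalizations}

Our hypotheses are stronger than those of \cite{BB} in one respect: we need \eqref{gnl}. It is used in Section 3 only in Lemmata \ref{rar}, \ref{area} and \ref{swept}, where compression supplies the dissipation that controls interactions at the rate $|x-y|^{-\alpha}$. The diagonalization, and the length and transversal estimates, need only strict hyperbolicity. We have not proved \eqref{bv} for linearly degenerate fields, so the full Euler system is not covered.

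We also do not claim that the viscous solutions are Lipschitz in $L^1$ with respect to their data, uniformly in $\varepsilon$. The relation \eqref{key} uses the special pair $(u_x,u_t)$ of solutions of the linearized equation. For the same reason, the limit is identified by a uniqueness theorem, and we obtain no rate of convergence.

Finally, the restriction $\alpha>1$ in Theorem \ref{th2} cannot be removed. For $\alpha\le1$, the large time profile differs from the Riemann solution already for the fractal Burgers equation \cite{AIK,AB}. Whether Theorem \ref{th1} has an analogue in that range remains open.

\end{document}
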